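# Global weak solutions of the Schrödinger flow with natural boundary conditions in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions of the Schrödinger flow from any compact manifold of dimension at least three, with natural boundary conditions and arbitrary finite energy data, into simply connected compact Kähler manifolds with generic metrics. The solutions are not unique. The proof rests on an h-principle, which also holds for all targets of negative holomorphic sectional curvature and for all closed Riemann surfaces without Killing fields.

## 1. Introduction

The Landau–Lifshitz equation $\partial_tu=u\times\Delta u$ for maps into $\mathbb S^2$ is the model case of the Schrödinger flow. For maps from a Riemannian manifold $M$ into a Kähler manifold $(N,J,h)$, the flow with natural boundary conditions reads
$$
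\begin{cases}\partial_tu=J(u)\tau(u)&\text{in }(0,\infty)\times M,\\ \partial_\nu u=0&\text{on }(0,\infty)\times\partial M,\\ u(0)=u_0:M\to N.\end{cases}\tag{1.1}
$$
This paper concerns the global solvability of (1.1) in the energy space.

### 1.1. Definitions and backgrounds

Throughout, $M$ is smooth, compact and connected, of dimension $m\ge3$, with possibly empty smooth boundary. The Kähler manifold $N$ is closed, connected and isometrically embedded in $\mathbb R^L$. We write $\|\cdot\|_p$ for the norm of $L^p(M)$, and $E(u)=\frac12\|\nabla u\|_2^2$.

Let $\mathbf J(p)$ be the skew matrix which equals $J$ on $T_pN$ and vanishes on the normal space. Then $J(u)\tau(u)=\mathbf J(u)\Delta u$.

**Definition 1.1.** A *weak solution* on an interval $I$ is a map $u\in C^0(I,L^2)$, with $u(t)\in W^{1,2}(M,N)$ and locally bounded energy, such that
$$
\int_M\langle u(t_2)-u(t_1),\varphi\rangle=\int_{t_1}^{t_2}\!\!\int_M\langle\nabla u,\nabla(\mathbf J(u)\varphi)\rangle\tag{1.2}
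$$
for all $t_1,t_2\in I$ and $\varphi\in C^\infty(M,\mathbb R^L)$.

Test functions need not vanish on $\partial M$, so (1.2) includes the boundary condition. For the round sphere, the part of (1.2) that is quadratic in $\nabla u$ vanishes, and weak limits of solutions are solutions. For a general target this part is only bounded in $L^1$.

### 1.2. Related works

Global weak solutions into $\mathbb S^2$ were found by Sulem, Sulem and Bardos [SSB] on $\mathbb R^m$, and by Y.D. Wang [W] on compact domains. Extensions with a similar divergence structure appear in [JW, CWW]. Maps from $\mathbb R^2$ into the hyperbolic plane are treated in [NSVZ]. For the damped equation, Alouges and Soyeur [AS] proved non-uniqueness.

For general Kähler targets, local regular solutions are due to Ding and Wang [DW]. See [TZ] for lower regularity on tori and [WZ] for global regularity on the circle. Chen and Wang [CW1, CW2] developed the local theory of (1.1) for $\mathbb S^2$ on three-dimensional domains. Both of their papers record the following question as open.

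**Problem.** *Does the Schrödinger flow from a Riemannian manifold into a Kähler manifold have global weak solutions?*

### 1.3. Main results

Let $H(e)$ be the holomorphic sectional curvature of a unit vector $e$. We assume one of two conditions.

- **(A1)** There is no unit speed geodesic $\gamma:\mathbb R\to N$ along which $H(\gamma')$ is a nonnegative constant.
- **(A2)** $N$ is a Riemann surface with no nonzero Killing field.

Condition (A1) holds when $H<0$. It also holds for an open and dense set of metrics in every Kähler class (Appendix A). Condition (A2) holds for every metric in genus at least two.

**Theorem 1.2.** *Let $N$ be simply connected and satisfy (A1) or (A2). For every $u_0\in W^{1,2}(M,N)$ and $\varepsilon>0$, problem (1.1) has infinitely many weak solutions on $[0,\infty)$ which are right-continuous in $W^{1,2}$ and satisfy*
$$
E(u(t))\le E(u(s))+\varepsilon\qquad\text{for all }0\le s\le t.
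$$

This covers generic Kähler metrics on K3 surfaces and on Fano manifolds, and every metric on the two-sphere without rotational symmetry. The main ingredient is an h-principle which needs no topological hypothesis.

**Theorem 1.3.** *Let $N$ satisfy (A1) or (A2). Let $I$ be an open interval, $v:I\times M\to N$ a smooth map with $\partial_\nu v=0$, and $\delta:I\to(0,\infty)$ a continuous function. Put $f=\partial_tv-J\tau(v)$. There is a weak solution $u\in C^0(I,W^{1,2})$, equal to $v$ on $\{f=0\}$, such that for every $t\in I$*
$$
\begin{gathered}
\|u-v\|_2\le\delta,\qquad \|\nabla(u-v)\|_2^2\le C\|f\|_1+\delta,\\
E(u)-E(v)\ge C^{-1}\|f\|_1-\delta.
\end{gathered}\tag{1.3}
$$
*Here $C$ depends only on $m$ and $N$.*

Thus, for these targets, weak solutions are not closed under weak convergence, and there are nonconstant solutions which are constant outside a compact subset of space-time. Taking for $v$ the static map $u_0$ and its perturbations, we also obtain infinitely many global solutions of bounded energy for every smooth $u_0$ with $\partial_\nu u_0=0$, whatever $\pi_1(N)$ is.

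The exact energy inequality does not restore uniqueness.

**Theorem 1.4.** *Under the assumptions of Theorem 1.2, there is a dense set of data $u_0\in W^{1,2}(M,N)$ for which (1.1) has infinitely many global weak solutions with $E(u(t))\le E(u_0)$ for all $t\ge0$.*

**Remark 1.5.** The conclusion of Theorem 1.3 fails if $N$ is simply connected and has a nonzero Killing field (Proposition 8.2). For metrics on the two-sphere it therefore holds *if and only if* (A2) holds.

The Problem is not settled here in full. We do not treat targets with Killing fields, the remaining exceptions to (A1) in higher complex dimension, or rough data when $\pi_1(N)\ne0$. We do not know whether $\varepsilon=0$ is possible for every datum.

Section 2 explains the method and Section 3 collects tools. Sections 4 and 5 contain the geometric part of the argument, and Section 6 proves the h-principle. Rough data are treated in Section 7, and the remaining theorems are proved in Section 8.

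## 2. Strategies in the proof of Theorem 1.2

### 2.1. Reducing the error of an approximate solution

We regard the error of an approximate solution as an external force. Since $m\ge3$, tiny balls can absorb this force through harmonic tails of size $|x|^{2-m}$, as in the "strange term" of Cioranescu and Murat [CM]. If the tail runs along a geodesic of $N$, the force reappears inside the ball with the same $L^1$ norm.

The new observation is that a small, rapidly rotating ripple in the direction $J\gamma'$ can make the force inside the ball strictly smaller. Its time derivative is large. However, the complex structure turns this derivative into a zero-mean force parallel to the existing one, which does not change the $L^1$ norm. What remains is a curvature term. The effect resembles Kapitza's vibrational averaging.

### 2.2. The outline of the proof

1. We iterate the reduction to obtain exact solutions. The scheme follows the pattern of convex integration [DS]. Repeated insertion of concentrated structures also goes back to Rivière [R].
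2. For rough data we take a weak limit of penalized Galerkin approximations (compare [Sh, W]). We mollify it, using a commutator estimate of the type in [CET], and return to $N$ by the Hardt–Lin projection [HL]. A random choice of shifts makes the estimates uniform in time.
3. The resulting local solutions end with no more energy than they start with. They can therefore be restarted indefinitely, much as dissipative solutions are concatenated in [BFH].

## 3. Preliminary

### 3.1. Geometric setup and subsolutions

We use $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, so that $H(e)=\langle R(Je,e)e,Je\rangle$. The unit tangent bundle is $UN$, the geodesic flow is $\mathcal G_s$, and $\gamma_e$ is the geodesic with initial velocity $e$. On a surface, $K$ denotes the Gauss curvature.

Let $\pi:\mathbb R^L\to\mathbb R^L$ be smooth, compactly supported, and equal to the nearest point projection near $N$. We extend $\mathbf J$ by multiplying $\mathbf J\circ\pi$ by a cutoff which is supported in a tubular neighborhood and equals $1$ near $N$. The *force* of a map $v$ is
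$$
F(v)=-\tau(v)-J\partial_tv,\qquad\text{so that}\qquad\partial_tv-J\tau(v)=JF(v).
$$

**Definition 3.1.** A *subsolution* on an open interval $I$ is a map $v\in C^0(I,W^{1,2}(M,N))$ such that:

1. $v$ is smooth off a closed subset of $I\times M$ all of whose time slices are null;
2. $F(v)$, defined pointwise off that set, belongs to $C^0(I,L^1)$;
3. (1.2) holds for $v$ with $\int_{t_1}^{t_2}\int_M\langle JF(v),\varphi\rangle$ added on the right.

We denote by $\mathcal O(v)$ the open set of interior regular points at which $F(v)\neq0$. Smooth maps satisfying the Neumann condition are subsolutions.

### 3.2. Preliminary lemmas

For $0<\lambda\le1$, let $S_\lambda=e^{\lambda^2\Delta}$ be the Neumann heat semigroup, with kernel $G_\lambda(x,y)$. We use the classical bounds (see [EI])
$$
|\nabla_x^jG_\lambda|+|\nabla_y^jG_\lambda|\le C\lambda^{-m-j}e^{-\operatorname{dist}(x,y)^2/C\lambda^2},\qquad j=0,1,2.\tag{3.1}
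$$
Put
$$
\vartheta_\lambda(z)=\|\nabla(z-S_\lambda z)\|_2+\lambda^{-1}\|z-S_\lambda z\|_2+\lambda\|\Delta S_\lambda z\|_2 .
$$
By the spectral theorem, this seminorm is at most $C\|\nabla z\|_2$, and it tends to $0$ with $\lambda$ for each $z\in W^{1,2}$. For a matrix function $A\in W^{1,2}$, define
$$
S_\lambda(A\Delta z)(x)=-\int_M\nabla_y\big(G_\lambda(x,y)A(y)\big)\cdot\nabla z(y)\,dy.
$$

**Lemma 3.2.** $\ \|S_\lambda(A\Delta z)-A\Delta S_\lambda z\|_1\le C\|\nabla A\|_2\,\vartheta_\lambda(z)$.

*Proof.* The difference equals
$$
\Lambda(z)(x)=-\int_M\nabla_y\big[G_\lambda(x,y)(A(y)-A(x))\big]\cdot\nabla z(y)\,dy .
$$
We have the standard translation estimate
$$
\iint\lambda^{-m}e^{-\operatorname{dist}(x,y)^2/C\lambda^2}|A(x)-A(y)|^2\,dx\,dy\le C'\lambda^2\|\nabla A\|_2^2.
$$
With (3.1) and the Cauchy–Schwarz inequality, it gives $\|\Lambda(z)\|_1\le C\|\nabla A\|_2\|\nabla z\|_2$. If $z$ is smooth and $\partial_\nu z=0$, integration by parts gives instead $\|\Lambda(z)\|_1\le C\lambda\|\nabla A\|_2\|\Delta z\|_2$. Apply the first bound to $z-S_\lambda z$ and the second to $S_\lambda z$. ∎

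**Lemma 3.3** ([HL]; see [D, §2.1] for this form). *If $N$ is simply connected, there are a compact set $\Sigma\subset\mathbb R^L\setminus N$, contained in finitely many affine planes of codimension three, and a smooth retraction $P:\mathbb R^L\setminus\Sigma\to N$ with $|\nabla^jP|\le C\operatorname{dist}(\cdot,\Sigma)^{-j}$ for $j=1,2$.*

Precompose $P$ with a map which equals $\pi$ near $N$ and the identity outside a thin tube. We may then fix $\eta>0$ such that $P=\pi$ and $\mathbf J=\mathbf J\circ\pi$ on the $3\eta$-neighborhood of $N$.

**Lemma 3.4** (Lovász local lemma [EL]). *Consider finitely many events of probability at most $p$, each mutually independent of all but at most $k\geq1$ of the others. If $4pk\le1$, then with positive probability none of them occurs.*

## 4. Rotating cores

Let $\Gamma=c_m|x|^{2-m}$ satisfy $-\Delta\Gamma=\delta_0$ in $\mathbb R^m$. Let $O_\alpha$ be the rotation by $\alpha$ in the $(x_1,x_2)$-plane, and $\partial_\theta=x_1\partial_2-x_2\partial_1$.

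**Definition 4.1.** A *core* for $e\in UN$ is a smooth map $V:\mathbb R^m\to N$, equal to $\gamma_e(\Gamma)$ outside a ball, together with a number $\omega\in\mathbb R$. Its force is
$$
F(V)=-\tau(V)-\omega J\partial_\theta V.
$$
For a function $\ell$ on $TN$, positively homogeneous of degree one, put $I_\ell(V)=\int_{\mathbb R^m}\ell(F(V))\,dx$.

The force of a core has compact support. Up to rotation, it is the force of the time-dependent map $V(O_{\omega t}x)$.

Here are the basic examples. Let $g$ be smooth, concave and nondecreasing, with $g(r)=r$ near $0$ and $g$ constant for large $r$. Put $s=g(\Gamma)$ and $\rho=-\Delta s$. Then $\rho\ge0$ and $\int\rho=1$. The *radial core* $V_0=\gamma_e(s)$ satisfies, for every $\omega$,
$$
F(V_0)=\rho\,\gamma_e'(s),\qquad \frac{\rho}{|\nabla s|^2}=-\frac{g''}{g'^2}(\Gamma)\quad\text{where }g'>0.\tag{4.1}
$$

**Lemma 4.2.** *Let $\gamma=\gamma_e$ and $0<s_0<s_1$. Assume one of the following.*

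*(i) $\ell(\xi)=|\xi|$, and $H(\gamma'(s))$ is negative or has positive derivative at $s_0$.*

*(ii) $N$ is a surface. The function $\ell$ is smooth, positively homogeneous of degree one, and invariant under the geodesic flow on a conic neighborhood of $\gamma'([0,s_1])$. Moreover $\langle\partial_\xi\ell(\gamma'(s_0)),\nabla K\rangle>0$.*

*Then $e$ has a core $V$ with $I_\ell(V)<\ell(e)$. In case (ii), the nonzero values of $F(V)$ lie in the given neighborhood.*

*Proof.* *Step 1: the derivatives of $\ell$.* We work in a parallel frame along $\gamma$. Put
$$
n=J\gamma',\qquad\mathcal K=R(\cdot,\gamma')\gamma',\qquad X(s)=\partial_\xi\ell(\gamma'(s)).
$$
Invariance says that the horizontal derivative of $\ell$ at $\xi$ in the direction $\xi$ vanishes. Differentiating this in $\xi$ shows that the horizontal gradient of $\ell$ at $\gamma'$ is $-X'$. Invariance then makes $\langle X,Y'\rangle-\langle X',Y\rangle$ constant for each Jacobi field $Y$. Together with homogeneity, this gives
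$$
X''+\mathcal KX=0,\qquad\langle X,\gamma'\rangle=\ell(e),\qquad\langle X',\gamma'\rangle=0.\tag{4.2}
$$
In case (i), $X=\gamma'$.

*Step 2: the variation.* Take a radial core $V_0$ with $g<s_1$. Let $V_\epsilon=\exp_{V_0}(\epsilon Y)$, where $Y$ is compactly supported in $\{\rho>0\}$. Then $\mathcal I(\epsilon)=I_\ell(V_\epsilon)$ is smooth near $0$, and $\mathcal I(0)=\ell(e)$.

Put $V_i=\partial_is\,\gamma'$, $\mathcal L_0=\Delta+|\nabla s|^2\mathcal K$ and $\mathcal L=\mathcal L_0+\omega J\partial_\theta$. Commuting derivatives and using $\partial_\theta V_0=0$, we find at $\epsilon=0$ that $\nabla_\epsilon F=-\mathcal LY$ and
$$
-\nabla_\epsilon^2F=\nabla_i\big(R(Y,V_i)Y\big)+2R(Y,V_i)\nabla_iY+(\nabla_YR)(Y,V_i)V_i+R(Y,\nabla_iY)V_i.\tag{4.3}
$$
The operator $\mathcal L$ is symmetric, and $\mathcal L(X(s))=-\rho X'$ by (4.2). Hence
$$
\mathcal I'(0)=-\int\rho\langle X',Y\rangle-\int\langle X,\mathcal LY\rangle=0.
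$$

*Step 3: the ripple.* Let $y=\zeta(|x|)x_1$ be a nonzero smooth function compactly supported in $\{\rho>0\}$. Set
$$
Y=yn+\omega^{-1}Z,\qquad Z=-J\mathcal L_0(y_\theta n).
$$
Since $y_{\theta\theta}=-y$ and $\mathcal L_0$ commutes with $\partial_\theta$, we have $J\partial_\theta Z=-\mathcal L_0(yn)$. Therefore
$$
\nabla_\epsilon F=\omega y_\theta\gamma'-\omega^{-1}\mathcal L_0Z.\tag{4.4}
$$

Let $\hat\ell(Y,\xi)$ be the value of $\ell$ on the parallel transport of $\xi$ to $\exp Y$. Then
$$
\mathcal I''(0)=\int\langle X,\nabla^2_\epsilon F\rangle+\int D^2\hat\ell_{(0,\rho\gamma')}\big[(Y,\nabla_\epsilon F),(Y,\nabla_\epsilon F)\big].\tag{4.5}
$$
By homogeneity, $\hat\ell_{\xi\xi}(\gamma',\cdot)=0$ and $\hat\ell_{Y\xi}(\cdot,\gamma')=-\langle X',\cdot\rangle$. Put $k(s)=\hat\ell_{YY}(0,\gamma')[n,n]$. By (4.4), the second integral in (4.5) is
$$
\int\rho ky^2-2\omega\int yy_\theta\langle X',n\rangle-2\int y_\theta\langle X',Z\rangle+O(\omega^{-1}).
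$$
The second term vanishes on integration in $\theta$. The third vanishes in case (i) because $X'=0$, and in case (ii) because $Z$ is parallel to $\gamma'$. In case (i) we also have $k=0$.

By (4.3), as $\omega\to\infty$ the first integral in (4.5) tends to
$$
\int y^2|\nabla s|^2\Big(\langle X',R(n,\gamma')n\rangle-\langle X,(\nabla_nR)(n,\gamma')\gamma'\rangle\Big)-\int\nabla s\cdot\nabla(y^2)\,\langle X,R(n,\gamma')n\rangle.
$$
In both cases $\langle X',R(n,\gamma')n\rangle=0$ and $\langle X,R(n,\gamma')n\rangle=-H\langle X,\gamma'\rangle$. The product involving $\nabla_nR$ is zero in case (i), and equals $\langle\nabla K,n\rangle\langle X,n\rangle$ in case (ii). Integrating the last term by parts, we obtain
$$
\lim_{\omega\to\infty}\mathcal I''(0)=\int y^2\big(\rho A(s)-|\nabla s|^2B(s)\big).\tag{4.6}
$$
Here $(A,B)=(H,H')$ in case (i), and $(A,B)=(k+K\ell(e),\langle X,\nabla K\rangle)$ in case (ii). These functions do not depend on $g$.

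*Step 4: the choice of parameters.* By hypothesis there is $\beta>0$ with $\beta A(s_0)<B(s_0)$. Choose $g$ so that $g'>0$ and $-g''=\beta g'^2$ at the point where $g=s_0$. Choose $y$ supported near the sphere $\{s=s_0\}$. By (4.1), the limit (4.6) is negative. Now fix $\omega$ large, and then $\epsilon\neq0$ small. ∎

## 5. Flexible targets

A *gauge* is a function $\ell:TN\to[0,\infty)$ which is convex and positively homogeneous of degree one on each fibre. It is *regular* if it is continuous and positive off the zero section. A vector $e\in U_pN$ is *extreme* for a regular gauge $\ell$ if $e/\ell(e)$ is an extreme point of $\{\ell\le1\}\cap T_pN$.

**Definition 5.1.** $N$ is *flexible* if there is a regular gauge $\ell$ such that every extreme vector $e$ has a core $V$ with $I_\ell(V)<\ell(e)$.

**Proposition 5.2.** *Condition (A1) implies flexibility.*

*Proof.* Take $\ell=|\cdot|$. If Lemma 4.2(i) does not apply to $e$, then $H(\gamma_e'(s))$ is nonnegative and nonincreasing for $s>0$. It has a limit $H_\infty\ge0$. Any limit point of $\gamma_e'(s)$ as $s\to\infty$ then generates a complete geodesic on which $H\equiv H_\infty$. This contradicts (A1). ∎

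For (A2) the gauge has to be adapted to $N$.

**Lemma 5.3.** *If $N$ is not flexible, there is a nonzero gauge $\ell_\infty$, Lipschitz on $UN$ and invariant under the geodesic flow, such that*
$$
\ell_\infty(e)\le I_{\ell_\infty}(V)\qquad\text{for every }e\in UN\text{ and every core }V\text{ for }e.\tag{5.1}
$$

*Proof.* *Step 1: construction.* For a regular gauge $\ell$, let $\mathcal T\ell(e)$ be the infimum of $I_\ell(V)$ over all cores for $e$. Radial cores show that $\mathcal T\ell$ is bounded.

It is also upper semicontinuous. Indeed, a core $V$ for $e$ yields cores $\pi\big(V+\chi(\gamma_{e'}(\Gamma)-\gamma_e(\Gamma))\big)$ for nearby $e'$, where $\chi=0$ near the origin and $\chi=1$ near infinity. Consequently the Lipschitz functions
$$
\mathcal T_j\ell(e)=\sup_{e'\in UN}\big(\mathcal T\ell(e')-j\operatorname{dist}(e,e')\big)
$$
decrease to $\mathcal T\ell$ as $j\to\infty$.

Let $\ell_0=|\cdot|$. For $j\ge1$, let $\ell_j$ be the largest gauge which on $UN$ lies below
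$$
\min\{\ell_{j-1},\ j^{-1}+\mathcal T_j\ell_{j-1}\}.\tag{5.2}
$$
Since (5.2) is continuous and positive, $\ell_j$ is regular. It agrees with (5.2) at its extreme vectors. The decreasing limit $\ell_\infty$ is an upper semicontinuous gauge. For each $k$ we have $\ell_\infty\le\lim_j\mathcal T_j\ell_k=\mathcal T\ell_k$. Dominated convergence now gives (5.1).

*Step 2: $\ell_\infty\ne0$.* Suppose otherwise. By Dini's theorem, $\ell_k\le\frac12\ell_0$ for some $k$. Fix $\beta>1$ with $\beta^k<2$, and let $\ell$ be the largest gauge below $\min_{0\le j\le k}\beta^j\ell_j$. It is regular, and its unit ball is the convex hull of the unit balls of the $\beta^j\ell_j$.

If $e$ is extreme for $\ell$, there is thus a $j$ such that $e$ is extreme for $\ell_j$ and $\ell(e)=\beta^j\ell_j(e)$. Here $j\ne0$, since $\beta^k\ell_k<\ell_0$. Also $\ell_j(e)<\ell_{j-1}(e)$, since $\ell\le\beta^{j-1}\ell_{j-1}$. By (5.2), $\ell_j(e)>\mathcal T\ell_{j-1}(e)$. Hence
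$$
\mathcal T\ell(e)\le\beta^{j-1}\mathcal T\ell_{j-1}(e)<\ell(e).
$$
So $N$ is flexible, a contradiction.

*Step 3: invariance.* Apply (5.1) to radial cores with $\rho$ concentrated near $\{s=t\}$. Upper semicontinuity gives $\ell_\infty(e)\le\ell_\infty(\mathcal G_te)$ for $t\ge0$.

Fix a small $t_0>0$. For $e'$ near $e$, join the base points of $e$ and $\mathcal G_{t_0}e'$ by the shortest geodesic. Its end tangents differ from $e$ and $\mathcal G_{t_0}e'$ by $O(\operatorname{dist}(e,e'))$. Since $\ell_\infty$ is $1$-Lipschitz on fibres,
$$
\ell_\infty(e)\le\ell_\infty(\mathcal G_{t_0}e')+C\operatorname{dist}(e,e').\tag{5.3}
$$
By Poincaré recurrence there are $e_j\to e$ and $t_j\to\infty$ with $\mathcal G_{t_j}e_j\to e$. Then
$$
\ell_\infty(\mathcal G_te)\le\ell_\infty(\mathcal G_{t+t_0}e_j)+o(1)\le\ell_\infty(\mathcal G_{t_j}e_j)+o(1)\le\ell_\infty(e)+o(1).
$$
Thus $\ell_\infty$ is invariant, and (5.3) shows that it is Lipschitz. ∎

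**Proposition 5.4.** *Condition (A2) implies flexibility.*

*Proof.* If $K$ is constant, then (A2) forces $K<0$, and Proposition 5.2 applies. So let $K$ be nonconstant, and suppose that $N$ is not flexible. From the gauge $\ell_\infty$ we shall produce a Killing field.

*Step 1: $\ell_\infty(\pm\nabla K)=0$.* Let a smooth function $\psi$ on $UN$ touch $\ell_\infty$ from above near $e_0$. Since $\ell_\infty$ is invariant, $d\psi(e_0)$ annihilates the geodesic vector field. Restrict $\psi$ to a small hypersurface through $e_0$ transversal to the flow. Extend it to be constant along short orbit segments, and then homogeneously.

We obtain an invariant function $\ell\ge\ell_\infty$, with equality on a short orbit segment through $e_0$, and with $d\ell=d\psi$ on $T_{e_0}UN$. If $\langle\partial_\xi\ell(e_0),\nabla K\rangle$ were positive, Lemma 4.2(ii) would give, for the initial vector $e$ of the segment,
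$$
I_{\ell_\infty}(V)\le I_\ell(V)<\ell(e)=\ell_\infty(e).
$$
This contradicts (5.1).

At any point of differentiability, $d\ell_\infty$ is a limit of such differentials $d\psi$. To see this, touch $\ell_\infty$ strictly from above by a $C^1$ function and approximate that function in $C^1$. Hence $\langle\partial_\xi\ell_\infty,\nabla K\rangle\le0$ almost everywhere.

On the other hand, the divergence theorem in the fibres and invariance of Liouville measure give
$$
\int_{UN}\langle\partial_\xi\ell_\infty,\nabla K\rangle=2\int_{UN}\ell_\infty(\xi)\langle\xi,\nabla K\rangle=2\frac d{ds}\Big|_{s=0}\int_{UN}\ell_\infty(\xi)K(\gamma_\xi(s))=0.
$$
So the first integrand vanishes almost everywhere. By continuity, $\ell_\infty$ is invariant in each fibre under translation by multiples of $\nabla K$.

*Step 2: the Killing field.* The function $b(\xi)=\ell_\infty(\xi)+\ell_\infty(-\xi)$ is a nonzero invariant field of seminorms with $b(\nabla K)=0$. Fix a nonempty regular level set of $K$. Every point of $N$ lies on a geodesic that meets this set orthogonally, and $b$ vanishes on the tangents of such a geodesic. So $b$ has a kernel in every fibre. Therefore
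$$
b=|\langle\Xi,\cdot\rangle|
$$
for a continuous vector field $\Xi$ defined up to sign.

Where $\Xi\ne0$, its local branches are Lipschitz and $\langle\Xi,\gamma'\rangle$ is constant along geodesics. These branches are Killing fields, hence holomorphic. By Radó's theorem, the continuous section $\Xi\otimes\Xi$ of $(T^{1,0}N)^{\otimes2}$ is holomorphic everywhere. As it is nonzero, the genus is $0$ or $1$.

In genus $1$ this section is a constant multiple of $\partial_z\otimes\partial_z$, so $\Xi$ has a global branch. In genus $0$, consider a zero of order $k$, where $\Xi\sim z^{k/2}\partial_z$. Along a ray into this point, the pair $(\Xi,\nabla\Xi)$ solves a linear ODE with bounded coefficients, as it does for every Killing field. It can neither blow up nor tend to zero, so $k=2$. Since $N$ is simply connected, $\Xi$ again has a global smooth branch. Both cases contradict (A2). ∎

## 6. The h-principle

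In this section $N$ is flexible with gauge $\ell$. Put $\mathcal F(v)(t)=\int_M\ell(F(v)(t))$, which is comparable to $\|F(v)(t)\|_1$.

**Lemma 6.1.** *There are $c,C>0$, depending only on $m$ and $N$, with the following property. Let $v$ be a subsolution on $I$, let $I'\subset I$ be a compact interval, and let $\delta>0$. There is a compact set $\mathcal C'\subset\mathcal O(v)$ such that, for all small $d>0$, there are a subsolution $v_d$ equal to $v$ off $\mathcal C'$ and a function $A_d(t)\ge0$ with*
$$
\begin{gathered}
\|v_d-v\|_{W^{1,1}}=o(1),\\
cA_d-o(1)\le\|\nabla(v_d-v)\|_2^2\le CA_d+o(1),\\
cA_d-o(1)\le\mathcal F(v)-\mathcal F(v_d)\le CA_d+o(1),
\end{gathered}\tag{6.1}
$$
*uniformly in $t\in I$ as $d\to0$. Moreover, $A_d\ge c(\mathcal F(v)-\delta)$ on $I'$.*

*Proof.* *Step 1: the choice of cores.* Extend $\ell$ to a function $\ell(q,\xi)$ on $N\times\mathbb R^L$ by projecting $\xi$ to $T_qN$. Fix $\xi\in U_pN$. By Minkowski's theorem, $\xi=\sum t_je_j$ with $e_j$ extreme, $t_j>0$ and $\ell(\xi)=\sum t_j\ell(e_j)$. Put $e=e_1$ and $b=t_1$, and choose a core $V$ for $e$ with
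$$
\kappa=\ell(e)-I_\ell(V)>0.
$$
We have $\ell(\xi-ae)\le\ell(\xi)-a\ell(e)$ for $|a|\le b$. Use continuity at $a=\pm b$ and then convexity in $a$. For $(q,\xi')\in UN$ within distance $\sigma$ of $(p,\xi)$, this gives
$$
\ell(q,\xi'-ae)\le\ell(q,\xi')-a\ell(e)+\epsilon_\sigma|a|\qquad(|a|\le b).\tag{6.2}
$$
Here and below, $\epsilon_\sigma\to0$ as $\sigma\to0$, independently of $v$.

Step 3 will fix $\sigma$ in terms of these data only. Finitely many of the resulting neighborhoods cover $UN$, so only finitely many cores are used.

*Step 2: one block.* Let $\chi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$. Let $\psi$ be the smooth function that equals $\Delta(\chi\Gamma)$ away from the origin, and put $\psi_d=d^{-m}\psi(\cdot/d)$. Then $\int\psi_d=1$. Let $0\le\zeta\le1$ be smooth, positive exactly on $(-1,1)$, and equal to $1$ on $[-\frac12,\frac12]$.

Consider a cylinder $Q=(t_Q-d,t_Q+d)\times B_d(x_Q)$ in a fixed compact subset of $\mathcal O(v)$. For small $d$, the map $(v,F(v)/|F(v)|)$ sends $Q$ into one of the neighborhoods of Step 1. We use its data $p,e,b,V,\omega$, and normal coordinates at $x_Q$. Put
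$$
a(t)=c_0|F(v)(t_Q,x_Q)|\,d^m\,\zeta\Big(\frac{t-t_Q}d\Big),\qquad r=a^{1/(m-2)},\qquad\alpha'=\omega r^{-2}.
$$
The constant $c_0=b/(2\sup|\psi|)$ ensures that $a|\psi_d|\le b|F(v)|$ on $Q$ for small $d$. Define
$$
W(t,x)=\begin{cases}V(O_{\alpha(t)}x/r(t)),&|x|\le d/2,\\ \gamma_e\big(a(t)\chi(x/d)\Gamma(x)\big),&|x|\ge d/4.\end{cases}
$$
The two formulas agree on the overlap because $r/d\to0$. Extended by $p$ outside $Q$, the map $W$ is smooth except at the two points $(t_Q\pm d,0)$.

By scaling,
$$
|W-p|\le Ca|x|^{2-m},\qquad|\nabla^jW|\le Ca(r+|x|)^{2-m-j}\quad(j=1,2).
$$
The variation of $a$ contributes at most $C|a'||x|^{2-m}$ to $\partial_tW$, with integral $C|a'|d^2=o(d^m)$. Replacing the metric by the Euclidean one changes $\Delta W$ by $O(ad)$ in $L^1$. In the tail, write $W=\gamma_e(s)$ and use $\Delta W=\gamma_e'\Delta s+\gamma_e''|\nabla s|^2$. With integrals over $B_d$, we obtain, uniformly in $t$,
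$$
\begin{gathered}
\int|W-p|+|\nabla W|=o(d^m),\qquad\int|\nabla W|^2\ge ca,\\
\int|\partial_tW|+|\Delta W|+|\nabla W|^2\le Ca+o(d^m),
\end{gathered}\tag{6.3}
$$
and
$$
F(W)=r^{-2}F(V)(O_\alpha x/r)-a\psi_de+o_{L^1}(d^m).\tag{6.4}
$$
The constants $c,C$ depend only on the core. The terms $o(d^m)$ may depend on $v$.

*Step 3: insertion.* On $Q$ put $v_d=\pi(v+W-p)$. Compare the chain rule for this map with the chain rules for $v=\pi(v)$ and $W=\pi(W)$. This gives
$$
\begin{aligned}
|F(v_d)-F(v)-F(W)|\le{}&C|W-p|\big(|\partial_tv|+|\Delta v|+|\nabla v|^2\big)+C|\nabla v||\nabla W|\\
&+C|v-p|\big(|\partial_tW|+|\Delta W|+|\nabla W|^2\big).
\end{aligned}
$$
By (6.3), the integral of the right side is at most $C\sigma a+o(d^m)$.

Note that $|v_d-W|\le C\sigma$ and $|v_d-v|\le C|W-p|$. Subadditivity and continuity of $\ell$, followed by (6.2), yield
$$
\begin{aligned}
\int\ell(F(v_d))&\le\int\ell\big(v,F(v)-a\psi_de\big)+aI_\ell(V)+\epsilon_\sigma a+o(d^m)\\
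&\le\int\ell(F(v))-\kappa a+\epsilon_\sigma a+o(d^m).
\end{aligned}
$$
The same comparison gives $\int\ell(F(v_d))\ge\int\ell(F(v))-Ca-o(d^m)$. Finally,
$$
|\nabla(v_d-v)-\nabla W|\le C\sigma|\nabla W|+C|W-p||\nabla v|.
$$
For a fixed small $\sigma$, the estimates (6.1) therefore hold on $B_d$, with $a$ in place of $A_d$ and $o(d^m)$ in place of $o(1)$.

The new map is a subsolution. Indeed, $\|F(v_d)-F(v)\|_1+\|v_d-v\|_{W^{1,2}}^2$ is $O(a+|a'|)$, which tends to zero at both ends of $Q$. In the modified region, $v_d$ is smooth in $x$ for every $t$, and smooth in $t$ for $x\ne x_Q$. So the integral identity persists.

*Step 4: covering.* Exhaust $\mathcal O(v)$ by increasing continuous cutoffs and apply Dini's theorem in $t$. We get a compact set $\mathcal C\subset\mathcal O(v)$ whose slices satisfy $\int_{M\setminus\mathcal C_t}\ell(F(v))\le\delta$ for $t\in I'$. Let $\mathcal C'\subset\mathcal O(v)$ be a compact neighborhood of $\mathcal C$.

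Take a maximal $6d$-separated set $\{x_i\}\subset M$. In each interior ball $B_{3d}(x_i)$ choose two disjoint closed balls of radius $d$. Over the first, stack cylinders with $t_Q\in2d\mathbb Z$. Over the second, stack cylinders with $t_Q\in d+2d\mathbb Z$. Insert a block in every cylinder whose center is within $10d$ of $\mathcal C$, and put $A_d=\sum_Qa_Q$.

Each time slice meets $O(d^{-m})$ cylinders, so (6.1) follows by summation. If $B_{6d}(x_i)$ meets $\mathcal C_t$, then one of the two stacks over it contains a block with $\zeta=1$ at time $t$. By uniform continuity, this block has
$$
a_Q(t)\ge c\int_{B_{6d}(x_i)\cap\mathcal C_t}\ell(F(v)).
$$
Summing over $i$ proves the last assertion. ∎

**Theorem 6.2.** *If $N$ is flexible, the conclusion of Theorem 1.3 holds for every subsolution $v$, with $f=JF(v)$.*

*Proof.* Let $I_j$ be increasing compact intervals exhausting $I$, and put $\delta_j(t)=2^{-j-3}\delta(t)$. Starting from $v_0=v$, we obtain $v_{j+1}$ from $v_j$ by Lemma 6.1. By induction, $\mathcal O(v_j)\subset\mathcal O(v)$.

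Put $z_j=v_{j+1}-v_j$ and $D_j=\mathcal F(v_j)-\mathcal F(v_{j+1})$. Each modification lies in a compact set, independent of $d$, near which $v$ and $v_j$ are smooth. Taking $d$ small, we can therefore arrange that on all of $I$
$$
\begin{gathered}
\|z_j\|_2+\Big|\int\langle\nabla z_j,\nabla v_j\rangle\Big|+\Big|\int\langle\nabla z_j,\nabla v\rangle\Big|\le\delta_j,\\
cD_j-\delta_j\le\|\nabla z_j\|_2^2\le CD_j+\delta_j,
\end{gathered}
$$
and that $\mathcal F(v_{j+1})\le(1-c)\mathcal F(v_j)+2^{-j}$ on $I_j$.

Thus $\mathcal F(v_j)$ and $\|z_j\|_{W^{1,2}}$ decay geometrically, locally uniformly in $t$. The sequence $v_j$ converges in $C^0_{\rm loc}(I,W^{1,2})$ to a map $u$, and $u$ satisfies (1.2).

The increments of $\|\nabla(v_j-v)\|_2^2$ and of $2E(v_j)$ both differ from $\|\nabla z_j\|_2^2$ by at most $2\delta_j$. Since $\sum D_j=\mathcal F(v)$, summation gives (1.3). ∎

Theorem 1.3 follows from Theorem 6.2 and Propositions 5.2 and 5.4.

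## 7. Subsolutions with finite energy data

Fix $u_0\in W^{1,2}(M,N)$ and put $E_0=E(u_0)$.

### 7.1. Galerkin approximation

**Lemma 7.1.** *There is $z\in C^0([0,\infty),L^2)$, with $z(0)=u_0$, $z(t)\in W^{1,2}(M,N)$ and $E(z(t))\le E_0$, which has the following property. For each $\lambda$, the map $S_\lambda z$ is Lipschitz in time, and for almost every $t$*
$$
\|\partial_tS_\lambda z-S_\lambda(\mathbf J(z)\Delta z)\|_1\le C\big(E_0-E(z(t))\big).\tag{7.1}
$$
*In particular, $z(t)\to u_0$ in $W^{1,2}$ as $t\to0$.*

*Proof.* Let $\Psi$ be a smooth function of $\operatorname{dist}(\cdot,N)^2$ which equals it near $N$, is positive off $N$, and is constant outside a thin tube. Then $\mathbf J\nabla\Psi=0$. Let $\Pi_j$ be the projection onto the Neumann eigenfunctions with eigenvalue at most $j^4$. Solve the ODE
$$
\partial_tz_j=\Pi_j\big[\mathbf J(z_j)\,\Pi_j(\Delta z_j-j\nabla\Psi(z_j))\big],\qquad z_j(0)=\Pi_ju_0.
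$$
Since $\mathbf J$ is skew, $E(z_j)+j\int\Psi(z_j)$ is conserved. Its value is at most $E_0+Cj^{-3}$, and the solution is global.

We have $j\|(1-\Pi_j)\nabla\Psi(z_j)\|_2\le Cj^{-1}$. Hence, for each finite sum $\varphi$ of eigenfunctions,
$$
\frac d{dt}\int\langle z_j,\varphi\rangle=\int\langle\nabla z_j,\nabla(\mathbf J(z_j)\varphi)\rangle+O(j^{-1}).
$$
By the Arzelà–Ascoli and Rellich theorems, a subsequence converges in $C^0_{\rm loc}L^2$, and weakly in $W^{1,2}$ at every time. The limit $z$ takes values in $N$.

Only the term quadratic in $\nabla z_j$ may fail to converge. Its defect at time $t$ is at most
$$
C\|\varphi\|_\infty\limsup_j\|\nabla(z_j-z)\|_2^2\le C\|\varphi\|_\infty\big(E_0-E(z(t))\big).
$$
Integrate in time and use Fatou's lemma. The resulting inequality extends to test functions $S_\lambda\varphi$ with $\varphi$ continuous, because their eigenfunction expansions converge in $C^1$. It gives the Lipschitz property, and it gives (7.1) by duality since $\|S_\lambda\varphi\|_\infty\le\|\varphi\|_\infty$.

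The last assertion follows from weak continuity and $E(z(t))\le E_0$. ∎

### 7.2. Mollification and projection

**Proposition 7.2.** *Let $N$ be simply connected. There is a function $\epsilon(t)$, tending to $0$ as $t\to0$, such that for every small $T>0$ there is a subsolution $v$ on $(0,T)$ with*
$$
\|v(t)-u_0\|_{W^{1,2}}+\|F(v)(t)\|_1\le\epsilon(t),
$$
*and with $v(t)\to z(T)$ in $L^2$ as $t\uparrow T$.*

*Proof.* *Step 1: mollification.* Put $\lambda=\lambda(t)=t(T-t)$. With a probability density $\zeta\in C_c^\infty(0,1)$, define
$$
w(t)=\int_0^1\zeta(\theta)\,S_\lambda z(t+\theta\lambda^2)\,d\theta.
$$
This map is smooth on $(0,T)\times M$ and satisfies the Neumann condition. By (3.1),
$$
|w|+\lambda|\nabla w|+\lambda^2|\nabla^2w|+\lambda^2|\partial_tw|\le C.\tag{7.2}
$$

In this proof, $o(1)$ tends to zero as $t\to0$, uniformly in $T$ and in $t'\in[t,t+\lambda^2]$. Since $z(t')\to u_0$ in $W^{1,2}$, we have $\vartheta_\lambda(z(t'))=o(1)$. Hence
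$$
\|w(t)-u_0\|_{W^{1,2}}+\lambda\|\Delta w(t)\|_2=o(1).\tag{7.3}
$$
With $\lambda$ held fixed, Lemmas 3.2 and 7.1 give
$$
\partial_{t'}S_\lambda z(t')=\mathbf J(z(t'))\Delta S_\lambda z(t')+o_{L^1}(1).\tag{7.4}
$$
Pair (7.4) with the bounded function $Y=S_\lambda(z(t_2)-z(t_1))$, where $t_1,t_2\in[t,t+\lambda^2]$, and integrate from $t_1$ to $t_2$. We get $\|Y\|_2^2\le o(\lambda)\|Y\|_2+o(\lambda^2)$. It follows that
$$
\|\operatorname{dist}(w(t),N)\|_2\le\|w(t)-z(t')\|_2=o(\lambda).\tag{7.5}
$$

Finally,
$$
\partial_tw=\int_0^1\zeta(\theta)\big[(1+2\theta\lambda\lambda')\partial_{t'}S_\lambda z+2\lambda\lambda'\Delta S_\lambda z\big](t+\theta\lambda^2)\,d\theta.
$$
The terms containing $\lambda\lambda'$ are $o(1)$ in $L^1$. By (7.5), replacing $\mathbf J(z(t'))$ by $\mathbf J(w(t))$ in (7.4) also costs $o(1)$. Thus
$$
\|\partial_tw-\mathbf J(w)\Delta w\|_1=o(1).\tag{7.6}
$$

*Step 2: bad cylinders.* Since $|\lambda'|\le T$, we can cover $(0,T)\times M$ by a locally finite family of cylinders $Q_\alpha$ with the following properties. Their duration is comparable to $\lambda^2$ and their radius to $\lambda$. Each doubled cylinder $Q_\alpha^*$ lies in $(0,T)\times M$ and meets a bounded number of the others.

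In rescaled coordinates, $Q_\alpha=(-1,1)\times B_\alpha$. Here $B_\alpha$ is either a unit ball whose double misses $\partial M$, or a unit half-ball in boundary normal coordinates with $\partial M=\{y_m=0\}$. Choose cutoffs $\zeta_\alpha\in C_c^\infty(Q_\alpha^*)$ which equal $1$ on $Q_\alpha$, satisfy the Neumann condition, and have uniformly bounded rescaled derivatives.

Call $\alpha$ *bad* if $\operatorname{dist}(w,N)\ge\eta$ somewhere in $Q_\alpha$. By (7.2), we then have $\operatorname{dist}(w,N)\ge\eta/2$ on a subset of $Q^*_\alpha$ of measure at least $c\lambda^{m+2}$. Integrate the square of (7.5) over a time interval of length $C\lambda^2$. This shows that
$$
\#\{\alpha\text{ bad}:\ Q_\alpha^*\text{ meets }\{t\}\times M\}=o(\lambda^{2-m}).\tag{7.7}
$$
Let $\mathcal B_t\subset M$ be the union of the slices of these cylinders. Its measure is $o(\lambda^2)$.

*Step 3: projection.* In rescaled coordinates put $\Theta(y)=(y_1,\dots,y_{m-1},y_m^2)$, and define
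$$
\tilde w=w+\sum_{\alpha\text{ bad}}\zeta_\alpha\,(b_\alpha+A_\alpha\Theta),\qquad D=\min\{1,\operatorname{dist}(\tilde w,\Sigma)\}.\tag{7.8}
$$
The entries of $b_\alpha\in\mathbb R^L$ and $A_\alpha\in\mathbb R^{L\times m}$ lie in $[-\eta',\eta']$, where $\eta'$ is fixed so that $|\tilde w-w|\le\eta$. The map $\tilde w$ satisfies (7.2) and the Neumann condition.

Outside the bad cylinders $Q_\alpha$, the function $D$ is bounded below. Lemma B.1 provides parameters for which
$$
\sup_{-1<t<1}\int_{B_\alpha}D^{-9/4}\,dy\le C\qquad\text{for every bad }\alpha.\tag{7.9}
$$
Set $v=P(\tilde w)$. This map is smooth off $\{D=0\}$, whose time slices are null, and
$$
|\partial_tv|+|\nabla^2v|+|\nabla v|^2\le C\lambda^{-2}D^{-2}.\tag{7.10}
$$

To integrate by parts across $\{D=0\}$, multiply test functions by $\min\{1,(kD-1)_+\}$. On compact time intervals the errors are bounded by $C\int_{\{D\le2/k\}}D^{-2}$, which tends to zero as $k\to\infty$. Hence $v(t)\in W^{1,2}$ for every $t$, and Definition 3.1(3) holds.

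By (7.9), (7.10) and Vitali's theorem, $v$ is continuous in $W^{1,2}$ and $F(v)$ is continuous in $L^1$. So $v$ is a subsolution.

*Step 4: estimates.* By (7.7), (7.9) and (7.10),
$$
\int_{\mathcal B_t}|F(v)|+|\nabla v|^2=o(1).
$$
Off $\mathcal B_t$ we have $v=\pi(w)$. With (7.3) and $\pi(u_0)=u_0$, this gives $\|v(t)-u_0\|_{W^{1,2}}=o(1)$.

The matrices $d\pi$ and $\mathbf J$ commute on $N$. Therefore, off $\mathcal B_t$,
$$
|F(v)|\le C|\partial_tw-\mathbf J(w)\Delta w|+C\operatorname{dist}(w,N)|\Delta w|+|\mathbf J(w)\,d^2\pi(w)(\nabla w,\nabla w)|.
$$
The first two terms are $o(1)$ in $L^1$ by (7.3), (7.5) and (7.6). By (7.3), the third converges in $L^1$ to the same expression for $u_0$. That expression is zero, because $d^2\pi(u_0)(\nabla u_0,\nabla u_0)$ is normal to $N$.

As $t\uparrow T$ we have $\lambda\to0$, $|\mathcal B_t|\to0$ and $w(t)\to z(T)$ in $L^2$. Hence $v(t)\to z(T)$ in $L^2$. ∎

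## 8. The proofs of the main theorems

**Proposition 8.1.** *Let $N$ be simply connected and flexible. Let $u_0\in W^{1,2}(M,N)$ and $\varepsilon>0$. For some $T>0$ there are infinitely many weak solutions on $[0,T]$ with $u(0)=u_0$, continuous in $W^{1,2}$ on $[0,T)$, such that*
$$
|E(u(t))-E_0|\le\varepsilon/2\quad(0\le t<T),\qquad E(u(T))\le E_0.
$$

*Proof.* Apply Theorem 6.2 to the subsolution $v$ of Proposition 7.2. Take $T$ small, and take a small function $\delta$ that tends to zero at both ends of $(0,T)$. The solution extends continuously in $L^2$ to $[0,T]$, with $u(0)=u_0$ and $u(T)=z(T)$. The stated properties follow from (1.3).

To obtain infinitely many solutions, let $Y\ne0$ be a smooth tangent field along $v$, compactly supported in the interior regular set. For small $\sigma$, the maps $\pi(v+\sigma Y)$ are distinct subsolutions to which the same argument applies. Each of them is approximated arbitrarily well in $C^0L^2$ by solutions. ∎

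**The proof of Theorem 1.2.** Consider weak solutions on compact intervals $[0,T]$ which start at $u_0$, are right-continuous in $W^{1,2}$ on $[0,T)$, and satisfy
$$
E(u(t))\le E(u(s))+\varepsilon,\qquad E(u(T))\le E(u(s))+\varepsilon/2\qquad(0\le s\le t\le T).\tag{8.1}
$$
Order them by extension. The solutions of Proposition 8.1 belong to this class.

Every member has a proper extension in the class. To obtain one, append a solution from Proposition 8.1 with datum $u(T)$. The identity (1.2) is additive in time, and both inequalities in (8.1) are preserved.

Take a maximal chain through one of the solutions of Proposition 8.1. Suppose that its end times have a finite supremum $T_*$. By the preceding paragraph, $T_*$ is not attained. By (1.2) and the energy bound, $u(t)$ converges in $L^2$ and weakly in $W^{1,2}$ as $t\uparrow T_*$. Lower semicontinuity of the energy along the end times of the chain gives (8.1) on $[0,T_*]$. This contradicts maximality.

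Thus each of the infinitely many local solutions has a global extension with the required properties. ∎

**The proof of Theorem 1.4.** Fix $u_0$ and a small $\mu>0$. Let $v$ be given by Proposition 7.2, and let $(t_0,x_0)$ be an interior regular point. Choose a smooth field $Y(x)$ tangent to $v(t_0)$, supported near $x_0$, with $\|Y\|_1=\mu$. Choose $\zeta\in C_c^\infty(-1,1)$ with $\zeta'(0)=1=\max|\zeta'|$, and put
$$
v_\sigma=\pi\Big(v+\sigma\zeta\Big(\frac{t-t_0}\sigma\Big)Y\Big).
$$
The spatial derivatives of $v$ change by $O(\sigma)$. The time derivative changes by $\zeta'Y+O(\sigma)$.

Apply Theorem 6.2 to $v_\sigma$, with $\delta$ tending to zero at both ends of $(0,T)$. Take $T$, then $\sigma$, and then $\delta$ sufficiently small. By (1.3), there are $c,C>0$ independent of $\mu$ such that on $(0,T)$
$$
\begin{gathered}
\|u(t)-u_0\|^2_{W^{1,2}}\le C\mu,\qquad E(u(t_0))\ge E_0+2c\mu,\\
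E(u(t))\le E_0+c\mu\quad\text{if }|t-t_0|\ge\sigma.
\end{gathered}
$$
The continuous function $E(u(t))$ therefore attains its maximum on $(0,T)$ at some time $t_1$.

Since $E(u(T))\le E_0$, Theorem 1.2 with $\varepsilon=c\mu$ gives infinitely many continuations beyond $T$, all with energy below $E(u(t_1))$. Hence the datum $u(t_1)$ has the required property. It lies within $(C\mu)^{1/2}$ of $u_0$. ∎

We close with the obstruction stated in Remark 1.5.

**Proposition 8.2.** *Let $N$ be simply connected with a nonzero Killing field. Then the conclusion of Theorem 1.3 is false.*

*Proof.* A Killing field of a compact Kähler manifold preserves the Kähler form. Since $N$ is simply connected, it equals $J\operatorname{grad}\mu$ for a nonconstant function $\mu$. Extend $\mu$ smoothly to $\mathbb R^L$.

Let $u$ be a weak solution, and put $w=S_\lambda u$. By (1.2) and Lemma 3.2,
$$
\|\partial_tw-\mathbf J(w)\Delta w\|_1\le C\|\nabla u\|_2\,\vartheta_\lambda(u).
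$$
The right side tends to zero with $\lambda$, locally boundedly in $t$. Pair the equation with $d\mu(w)$, integrate by parts and let $\lambda\to0$. We obtain
$$
\frac d{dt}\int_M\mu(u)=\int_M\sum_i\big\langle\nabla_{\partial_iu}(J\operatorname{grad}\mu),\partial_iu\big\rangle=0.
$$
So a spatially constant map $v(t)$ along which $\mu$ varies cannot be approximated by weak solutions. ∎

## Appendix A. Genericity of condition (A1)

**Proposition A.1.** *In every Kähler class, the metrics satisfying (A1) form an open and dense set in the $C^\infty$ topology.*

*Proof.* Suppose metrics violating (A1) converge. A subsequence of the initial vectors of the offending geodesics converges, and the limiting geodesic violates (A1). This proves openness.

For density, let $n=\dim_{\mathbb R}N$. Choose a finite-dimensional space $\mathcal P\subset C^\infty(N)$ which realizes every $(2n+4)$-jet at every point. For small $\phi\in\mathcal P$, let $h_\phi$ be the metric obtained by adding $i\partial\bar\partial\phi$ to the Kähler form. For $e$ in the unit bundle of $h$, put
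$$
H_j(\phi,e)=\frac{d^j}{ds^j}\Big|_{s=0}\langle R(J\gamma_e',\gamma_e')\gamma_e',J\gamma_e'\rangle,\qquad1\le j\le2n,
$$
where the geodesic, the curvature and the inner product are those of $h_\phi$.

Choose holomorphic coordinates centered at the base point, with $e=\partial/\partial(\operatorname{Re}z_1)$. Vary $\phi$ in a direction having the $(2n+4)$-jet of $(\operatorname{Re}z_1)^{j+4}$. The metric changes by $O(|z|^{j+2})$. The component $R_{1\bar11\bar1}$ changes by a nonzero multiple of $(\operatorname{Re}z_1)^j$, and all other changes of curvature are $O(|z|^{j+1})$.

Thus $H_i$ is unchanged for $i<j$, while $H_j$ has nonzero derivative. So $(H_1,\dots,H_{2n})$ is a submersion. Since $\dim UN=2n-1$, its zero set has dimension $\dim\mathcal P-1$ and projects to a null subset of $\mathcal P$. For $\phi$ outside this subset, $H$ is constant along no geodesic. ∎

## Appendix B. The choice of shifts

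**Lemma B.1.** *The parameters in (7.8) can be chosen so that (7.9) holds, with $C$ independent of $\alpha$ and $T$.*

*Proof.* Choose all entries independently and uniformly in $[-\eta',\eta']$. Fix a bad index $\alpha$ and work in rescaled coordinates on $Q_\alpha$. Put $q=23/8$ and
$$
Z_\alpha(t)=\int_{B_\alpha}D(t,y)^{-q}\,dy.
$$

*Step 1: a second moment bound.* Since $q<3$ and $\Sigma$ lies in finitely many planes of codimension three, the mean of $\min\{1,\operatorname{dist}(\cdot,\Sigma)\}^{-q}$ over any ball of radius $r\le C$ is at most $C'r^{-q}$.

Fix $t,y,y'$, put $r=|\Theta(y)-\Theta(y')|$, and condition on the parameters with index different from $\alpha$. The vector $A_\alpha(\Theta(y')-\Theta(y))$ has density at most $Cr^{-L}$, supported in a ball of radius $Cr$. Given $A_\alpha$, the vector $b_\alpha+A_\alpha\Theta(y)$ has bounded density, supported in a fixed ball. Hence
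$$
\mathbb E\big[D(t,y)^{-q}D(t,y')^{-q}\big]\le C|\Theta(y)-\Theta(y')|^{-q}.
$$
Since $m-1\ge2$, integration in $y_1,\dots,y_{m-1}$ bounds the right side by $C|y_m^2-y_m'^2|^{2-q}$. This is integrable in $(y_m,y_m')$ because $q-2<1$. Therefore $\mathbb E\int_{-1}^1Z_\alpha^2\,dt\le C$.

*Step 2: a simultaneous choice.* The event $\{\int Z_\alpha^2>\Lambda\}$ has probability at most $C/\Lambda$. It depends only on the parameters of those doubled cylinders that meet $Q_\alpha$. For a fixed large $\Lambda$, Lemma 3.4 shows that any finite family of these events can be avoided.

By Fatou's lemma, their complements are closed in the compact product space of parameters. So all the events can be avoided at once.

*Step 3: a bound at every time.* Let $Y(t)=\int_{B_\alpha}D^{-9/4}\,dy$, so that $Y\le Z_\alpha$. The function $D$ is uniformly Lipschitz in rescaled time, and $q=\frac94+\frac58$. Whenever the right side is finite, we thus have
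$$
|Y(t)-Y(t')|\le C|t-t'|^{5/8}\big(Z_\alpha(t)+Z_\alpha(t')\big).
$$
Given $t$, use $\int Z_\alpha^2\le\Lambda$ to choose times $t_k$, $k\ge0$, with $|t_k-t|\le2^{-k}$ and $Z_\alpha(t_k)\le(2^k\Lambda)^{1/2}$. Then $Y(t_0)\le C$ and $|Y(t_{k+1})-Y(t_k)|\le C2^{-k/8}$. Fatou's lemma gives $Y(t)\le\liminf Y(t_k)\le C$. ∎
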